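# On a Bousfield–Kuhn Functor of Infinite Height and the Units of Commutative Ring Spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a functor from pointed spaces to spectra which recovers every $p$-complete finite spectrum from its underlying infinite loop space. We show that every other infinite delooping of that space differs from the given one only at chromatic height at most one. As an application, we describe the units of any finite $p$-complete commutative ring spectrum, in large degrees, in terms of its Tate-valued Frobenius.

## 1. Introduction

### 1.1 Background

A commutative ring spectrum $R$ has an additive spectrum, $R$ itself, and a multiplicative one, $\mathrm{gl}_1R\simeq\Omega\,\mathrm{pic}(R)$. The second controls orientations, Thom spectra and twisted cohomology. The translation $x\mapsto x-1$ identifies the base point components of their underlying spaces. Their deloopings differ, and this is what makes maps into $\mathrm{gl}_1R$ hard to compute.

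Using the Segal conjecture and the Tate-valued Frobenius, Carmeli [Ca] determined the connective spectra of maps from $\mathbb Z$ to the Picard spectra of the sphere and of the spherical Witt vectors. Strict units have since been studied for spherical group rings [CNY] and for topological modular forms [LL]. These results test $\mathrm{gl}_1R$ against the single spectrum $\mathbb Z$. Describing $\mathrm{gl}_1R$ itself leads to a more basic question: how much of a spectrum does its underlying space remember?

After chromatic localization, the answer is known.

**Theorem** (Bousfield [B1, B2], Kuhn [Ku]). *For each $h\ge1$ there is a functor $\Phi_h$ from pointed spaces to $T(h)$-local spectra with $\Phi_h\Omega^\infty\simeq L_{T(h)}$. It commutes with $\Omega$, and inverts maps that are bijective on homotopy groups in large degrees.*

Applied to $x\mapsto x-1$, this gives Rezk's logarithms $\mathrm{gl}_1R\to L_{K(h)}R$ [Re]. These functors see one height at a time, and do not say how the heights are glued together.

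Much less is known without localizing. A space determines its delooping in the stable range (see [MS] for the application to units). Adams and Priddy proved uniqueness of the delooping of $BSO$ at each prime [AP]. At odd primes, May and Tornehave split the image of $J$ off the units of the sphere [May], and Miller and Priddy studied the remaining part [MP].

This paper gives an unlocalized answer for finite spectra.

### 1.2 Main Results

Fix a prime $p$. Spectra are $p$-complete, and *finite* means lying in the thick subcategory generated by the $p$-complete sphere $\mathbb S$.

**Theorem A** (Theorem 2.5). *There are a functor $\Phi_\infty$ from the $\infty$-category of pointed spaces to that of spectra, and a natural map $\lambda_X\colon X\to\Phi_\infty\Omega^\infty X$, such that:*

1. *$\lambda_Y$ is an isomorphism for every finite spectrum $Y$.*
2. *$\Phi_\infty$ inverts maps that are bijective on homotopy groups in large degrees.*

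No connectivity is assumed, so $\Phi_\infty$ also recovers the negative homotopy groups of $Y$.

**Corollary.** *Let $Y$ be a finite spectrum.*

1. *Among finite spectra, $Y$ is determined by the homotopy type of any connective cover of the space $\Omega^\infty Y$.*
2. *For every spectrum $X$, the map $\mathrm{Map}(X,Y)\to\mathrm{Map}_*(\Omega^\infty X,\Omega^\infty Y)$ has a natural retraction, namely $g\mapsto\lambda_Y^{-1}\Phi_\infty(g)\lambda_X$.*

Suspension spectra of connected finite complexes can also be told apart from one another by Snaith's splitting and a cancellation argument. That argument is not functorial, and does not apply to other finite spectra or to connective covers.

Our second result concerns arbitrary deloopings of $\Omega^\infty Y$. Call a square of spectra *cartesian in large degrees* if its total fiber is bounded above.

**Theorem B** (Theorem 4.3). *Let $Y$ be a finite spectrum, $X$ any spectrum, and $g$ an equivalence between connective covers of the spaces $\Omega^\infty X$ and $\Omega^\infty Y$. Then*
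$$\log:=\lambda_Y^{-1}\Phi_\infty(g)\lambda_X\colon X\to Y$$
*is a $T(h)$-equivalence for every $h\ge2$, and the square*
$$\begin{array}{ccc}X&\xrightarrow{\ \log\ }&Y\\ \downarrow&&\downarrow\\ L_{K(1)}X&\longrightarrow&L_{K(1)}Y\end{array}$$
*is cartesian in large degrees.*

Since $\Phi_1(g)$ identifies the two lower corners, a high connective cover of $X$ is determined by $Y$ and one endomorphism of $L_{K(1)}Y$. In particular, if $Y$ has type at least $2$, then all infinite deloopings of $\Omega^\infty Y$ agree on high connective covers.

For spectra of units we identify this endomorphism. If $R$ is a finite commutative ring spectrum, the canonical map $R\to R^{tC_p}$ is invertible, so the Tate-valued Frobenius of [NS] is a ring endomorphism $\varphi$ of $R$. Let $|BC_p|\in\pi_0L_{K(1)}\mathbb S$ be the semiadditive cardinality. By [CY], it equals $1$ for odd $p$, and $1+\varepsilon$ for $p=2$, where $\varepsilon$ is the element of order two.

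**Theorem C** (Theorems 4.6 and 4.7). *For every finite commutative ring spectrum $R$ there is a square*
$$\begin{array}{ccc}\mathrm{gl}_1R&\xrightarrow{\quad\log\quad}&R\\ \downarrow&&\downarrow\\ L_{K(1)}R&\xrightarrow{\,1-|BC_p|\varphi\,}&L_{K(1)}R\end{array}$$
*which is cartesian in large degrees. The right map is the localization, and the left map is Rezk's logarithm followed by an automorphism. If $\varphi$ is invertible, the map from $\mathrm{gl}_1R$ to the pullback is bijective on $\pi_i$ for all $i\ge1$.*

This applies to the spherical Witt vectors of finite fields, to group rings of finite abelian groups, and to truncated polynomial rings.

**Remark.** Low degrees must be excluded in general. For $R=\mathbb S[S^1]$, the tautological map $\Sigma\mathbb Z\to\mathrm{gl}_1R$ is nonzero on $\pi_1$, while the pullback receives no nonzero maps from $\Sigma\mathbb Z$. We also note that our $\Phi_\infty$ depends on an ultrafilter, and that we do not determine which endomorphisms of $L_{K(1)}Y$ occur in Theorem B.

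### 1.3 Outline of the Proofs

Let $T$ be a torus of rank $n$. By the Segal conjecture, $Y^{BT}$ has a summand $\Sigma^nY\otimes BT_+$, and the other summands are inflated from proper quotients of $T$. Thus the space $\mathrm{Map}(BT,\Omega^\infty Y)$ contains a copy of $Y$ shifted up by $n$. Near degree $n$ we are in a stable range, where a space determines a spectrum.

We remove the inflated summands by a finite colimit. We remove the higher cells of $BT$ using a group of automorphisms of order prime to $p$, following Quillen's weight argument for $\mathbb F_q^\times$ [Q]. Both operations make sense for any pointed space. Letting $n$ tend to infinity gives Theorem A.

For Theorem B, we use the circle transfer to turn a map $\Omega^\infty X\to\Omega^\infty Y$ into a map of deloopings. The result is a limit of averages over finite cyclic groups. On $K(h)$-homology, each average changes the Bousfield–Kuhn image of the map by a multiple of $p^{h-1}$, which is zero when $h\ge2$. A quantitative form of chromatic convergence then turns periodic information into information about homotopy groups.

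Theorem C follows by computing the canonical map of $\mathrm{gl}_1R$ after $K(1)$-localization. The strict Picard spectrum of [Ca] controls the low degrees.

### 1.4 Organization

Section 2 constructs $\Phi_\infty$. Section 3 deloops unstable maps into finite spectra. Section 4 proves Theorems B and C.

### 1.5 Conventions

- Tensor products, homotopy orbits and $\mathrm{gl}_1$ are $p$-completed unless we say otherwise. Homology has coefficients in $\mathbb F_p$.
- For a space $K$, we write $X^K=\hom(\Sigma^\infty_+K,X)$.
- Let $G$ be a finite group or a torus, of dimension $d$, acting trivially on $X$. We write $\mathrm{Nm}\colon\Sigma^dX_{hG}\to X^{BG}$ for the norm and $t_G\colon\Sigma^dX\to X^{BG}$ for its restriction to the base point. We write $\epsilon\colon X_{hG}\to X$ for the collapse and $\inf$ for pullback from a quotient of $G$.
- $L_h$ denotes localization at $K(0)\oplus\dots\oplus K(h)$.

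## 2. Tori and the Functor $\Phi_\infty$

In §2.1 we decompose the maps from the classifying space of a torus to a finite spectrum. In §2.2 we isolate one cell of this decomposition, and in §2.3 we prove Theorem A.

### 2.1 The Segal Conjecture for Tori

We use two known results.

**(S1)** [AGM] For an elementary abelian $p$-group $V$, the maps $\inf\circ\mathrm{Nm}$ give an isomorphism $\bigoplus_{W\le V}\mathbb S_{h(V/W)}\simeq\mathbb S^{BV}$. For $V=C_p$ this is the theorem of Lin and Gunawardena.

**(S2)** [NS, Lemmas I.2.1, II.4.1, II.4.2] Let $G$ be $S^1$ or $C_{p^k}$ with $k\ge1$, and let $d=\dim G$. If $X$ is a bounded below spectrum with $G$-action, the norm $\Sigma^dX_{hG}\to(X_{hC_p})^{h(G/C_p)}$ is an isomorphism.

Let $\Lambda$ be a free $\mathbb Z_p$-module of rank $n$, and let $\mathcal P$ be the finite poset of lattices $\Lambda\subseteq A\subseteq p^{-1}\Lambda$. Put $B_A=K(A,2)$. A basis of $\Lambda$ identifies $B_\Lambda$ with the $p$-completion of $BT$, where $T=(S^1)^n$. It identifies the other $B_A$ with the completions of $B(T/W)$, for $W\le V:=T[p]$.

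**Definition 2.1.** For a diagram of spectra $D$ indexed by $\mathcal P^{\mathrm{op}}$, set
$$\mathrm{tcof}\,D=\mathrm{cofib}\big(\operatorname*{colim}_{A\ne\Lambda}D(A)\to D(\Lambda)\big).$$
We say that $D$ is *free* on maps $N_A\to D(A)$ if $\bigoplus_{A'\supseteq A}N_{A'}\to D(A)$ is an isomorphism for every $A$.

A free diagram is a sum of left Kan extensions from single objects, so in that case $N_\Lambda\to\mathrm{tcof}\,D$ is an isomorphism. Additive functors, such as the truncations $\tau_{[a,b]}$, preserve freeness.

The following is a form of the Segal conjecture for tori (compare [Fe]).

**Proposition 2.2.** *There are maps $M_A\to\mathbb S^{B_A}$, natural in automorphisms of $\Lambda$, with the following properties.*

1. *For finite $Y$, the diagram $A\mapsto Y^{B_A}$ is free on the spectra $Y\otimes M_A$.*
2. *A basis of $\Lambda$ identifies $M_\Lambda\to\mathbb S^{B_\Lambda}$ with the norm $\Sigma^n\mathbb S_{hT}\to\mathbb S^{BT}$.*
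3. *The resulting isomorphism $H_*(M_\Lambda)\cong H_{*-n}(B_\Lambda)$ is $SL(\Lambda)$-equivariant.*

*Proof.* The map $q_A\colon B_A\to B_{p^{-1}\Lambda}$ has fiber the classifying space of the elementary abelian group $p^{-1}\Lambda/A$. Fiberwise orbits and fixed points give a norm map of local systems $q_{A!}\mathbb S\to q_{A*}\mathbb S$. Define $M_A\to\mathbb S^{B_A}$ by taking its global sections. By (S1), the map
$$\bigoplus_{A'\supseteq A}q_{A'!}\mathbb S\to q_{A*}\mathbb S$$
is an isomorphism on fibers. Taking global sections and tensoring with $Y$ proves (1).

A basis gives $M_\Lambda\simeq(\mathbb S_{hV})^{h(T/V)}$. Applying (S2) to one circle factor at a time shows that the norm $\Sigma^n\mathbb S_{hT}\to M_\Lambda$ is an isomorphism. Transitivity of norms gives (2).

The forgetful map $M_\Lambda\to\mathbb S_{hV}$ is equivariant for $\mathrm{Aut}(\Lambda)$. Under (2) it is the transfer $\Sigma^n\mathbb S_{hT}\to\mathbb S_{hV}$, a tensor product of $n$ transfers $\Sigma\mathbb S_{hS^1}\to\mathbb S_{hC_p}$. Each factor is an isomorphism onto the odd homology, by the Gysin sequence. Hence $H_*(M_\Lambda)$ embeds in $H_*(BV)$, and $SL(\Lambda)$ acts on it through $SL_n(\mathbb F_p)$. Elements of $SL_n(\mathbb Z)$ preserve the orientation of $T/V$, so they commute with the transfer on homology. Since $SL_n(\mathbb Z)$ surjects onto $SL_n(\mathbb F_p)$, this proves (3). ∎

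### 2.2 Isolating the Bottom Cell

From now on let $q=p^n$ and $\Lambda=W(\mathbb F_q)$, with a fixed basis. Let $\Gamma\subseteq\mathbb F_q^\times$ be the group of elements of norm one. It is cyclic of order $N=(q-1)/(p-1)$, which is prime to $p$. It acts on $\Lambda$ through Teichmüller lifts, with determinant one.

**Lemma 2.3.** *The bottom cell $\Sigma^n\mathbb S\to(M_\Lambda)_{h\Gamma}$ has $3n$-connective cofiber.*

*Proof.* By Proposition 2.2(3), it suffices to show that $H_{2i}(B_\Lambda)$ has no $\Gamma$-coinvariants for $0<i<n$. Over $\mathbb F_q$, the characters in this representation are
$$\gamma\mapsto\gamma^{e},\qquad e=\sum_{j=0}^{n-1}a_jp^j,\qquad a_j\ge0,\qquad\sum_ja_j=i.$$
Suppose $N$ divides $e$, with $i>0$ minimal. If some $a_j\ge p$, subtract $p$ from $a_j$ and add $1$ to $a_{j+1}$, reading indices modulo $n$. This preserves $e$ modulo $q-1$ and lowers $i$, a contradiction. So the $a_j$ are the base $p$ digits of $e=cN$, with $1\le c\le p-1$. These digits all equal $c$, and therefore $i=cn\ge n$. ∎

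### 2.3 The Construction

In this subsection we also use spectra that are not $p$-complete. For a pointed space $Z$ and $m\ge2$, put
$$w_m(Z)=\tau_{\le2m-2}\,\Sigma^\infty\tau_{\ge m}Z.$$
By the Freudenthal theorem, the counit gives a natural isomorphism $w_m(\Omega^\infty X)\simeq\tau_{[m,2m-2]}X$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and write $\prod_{\mathcal U}E_k=\operatorname{colim}_{U\in\mathcal U}\prod_{k\in U}E_k$. This construction is exact, and its homotopy groups are the ultraproducts of those of the $E_k$.

**Definition 2.4.** For $k\ge0$, take $n=3k+2$ and $m=2k+2$, and let $\Lambda,\Gamma$ be as above. Define
$$\Psi_k(Z)=\Sigma^{-n}\Big(\mathrm{tcof}_{A}\ w_m\mathrm{Map}(B_A,Z)\Big)_{h\Gamma},\qquad\Phi_\infty(Z)=\Big(\prod\nolimits_{\mathcal U}\Psi_k(Z)\Big)^\wedge_p.$$
The mapping spaces are unbased, and are pointed by the constant map.

Note that $[m,2m-2]=[n-k,n+k]$. So truncating the transfer $t_T\colon\Sigma^nX\to X^{B_\Lambda}$ gives a natural map
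$$\lambda_k\colon\tau_{[-k,k]}X\to\Psi_k(\Omega^\infty X).$$
We define $\lambda_X$ as the composite
$$X\to\prod\nolimits_{\mathcal U}X\xleftarrow{\ \simeq\ }\prod\nolimits_{\mathcal U}\tau_{\ge-k}X\xrightarrow{\ \simeq\ }\prod\nolimits_{\mathcal U}\tau_{[-k,k]}X\xrightarrow{(\lambda_k)}\Phi_\infty\Omega^\infty X.$$

**Theorem 2.5.** *The map $\lambda_Y$ is an isomorphism for every finite $Y$. The functor $\Phi_\infty$ inverts maps that are bijective on homotopy groups in large degrees.*

*Proof.* By Proposition 2.2(1), the diagram $A\mapsto\tau_{[m,2m-2]}Y^{B_A}$ is free. Its total cofiber is therefore $\tau_{[m,2m-2]}(Y\otimes M_\Lambda)$, compatibly with $\Gamma$. Orbits by $\Gamma$ commute with truncation because $|\Gamma|$ is prime to $p$. Hence $\Sigma^n\lambda_k$ is the truncation to $[m,2m-2]$ of the bottom cell
$$\Sigma^nY\to Y\otimes(M_\Lambda)_{h\Gamma}.$$
If $Y$ is $c$-connective, the cofiber of this map is $(3n+c)$-connective by Lemma 2.3. So $\lambda_k$ is an isomorphism for all large $k$. Finally, $Y\to\prod_{\mathcal U}Y$ is an isomorphism modulo $p$, since the groups $\pi_i(Y/p)$ are finite. This proves the first claim.

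For the second, it suffices to treat $\tau_{\ge a}Z\to Z$. The space $\mathrm{Map}(B_A,\tau_{<a}Z)$ is $(a-1)$-truncated. Hence $\mathrm{Map}(B_A,\tau_{\ge a}Z)\to\mathrm{Map}(B_A,Z)$ is bijective on $\pi_i$ for $i\ge a$, and $\Psi_k$ inverts the map once $2k+2\ge a$. ∎

## 3. Delooping Unstable Maps

In this section $X$ is any spectrum and $Y$ is finite. A pointed map $g\colon\Omega^\infty X\to\Omega^\infty Y$ induces, through $\Phi_h$, a homomorphism
$$g_h\colon K(h)_*X\to K(h)_*Y.$$
We show that one map of spectra induces all the $g_h$ with $h\ge2$. In §3.1 we define averaging operators, which we study for finite cyclic groups in §3.2 and for the circle in §3.3.

### 3.1 Averaging Operators

Let $\mathcal M(X,Y)=[\Sigma^\infty\Omega^\infty X,Y]$ be the group of homotopy classes of such maps. For a finite pointed complex $Z$, the group $[\Sigma^\infty Z,Y]$ is a finitely generated $\mathbb Z_p$-module, hence compact. Cofiltered limits of compact groups are exact, so $\mathcal M(X,Y)$ is the limit of these groups over the finite subcomplexes $Z$ of $\Omega^\infty X$. This makes it profinite. The looping map $\mathcal M(\Sigma X,\Sigma Y)\to\mathcal M(X,Y)$ is continuous, and it preserves $g_h$ up to the shift in degree.

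**Lemma 3.1.** *For $x\in K(h)_*X$, the function $g\mapsto g_h(x)$ is locally constant on $\mathcal M(X,Y)$.*

*Proof.* Write $g=\Omega^\infty\tilde g\circ\eta$, where $\eta\colon\Omega^\infty X\to\Omega^\infty\Sigma^\infty\Omega^\infty X$ is the unit. Then $g_h(x)=\tilde g_*(\eta_h(x))$. The class $\eta_h(x)$ is supported on a finite subcomplex $Z$ of $\Omega^\infty X$. So $g_h(x)$ depends only on the class of $\tilde g$ in $[\Sigma^\infty Z,Y]/p$. ∎

By (S1), we have an $S^1/C_p$-equivariant isomorphism $Y_{hC_p}\oplus Y\simeq Y^{BC_p}$. Let $G$ be $S^1$ or $C_{p^k}$ with $k\ge1$, of dimension $d$. Taking $G/C_p$-fixed points and using (S2), we obtain
$$(\mathrm{Nm},\inf)\colon\ \Sigma^dY_{hG}\oplus Y^{B(G/C_p)}\xrightarrow{\ \simeq\ }Y^{BG}.\tag{3.1}$$
This splitting is natural in $Y$, equivariant for $S^1/G$, and compatible with restriction from $S^1$ to $C_{p^k}$. Let $s_G$ be the projection to the first summand, and put $r_G=\epsilon\circ s_G\colon Y^{BG}\to\Sigma^dY$.

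**Definition 3.2.** For $g\in\mathcal M(X,Y)$, let $D_Gg\in\mathcal M(\Sigma^dX,\Sigma^dY)$ be the composite
$$\Omega^\infty\Sigma^dX\xrightarrow{t_G}\mathrm{Map}(BG,\Omega^\infty X)\xrightarrow{g}\mathrm{Map}(BG,\Omega^\infty Y)\xrightarrow{r_G}\Omega^\infty\Sigma^dY.$$

These operators commute with looping. Note that $D_{S^1}g$ is a map between deloopings of the source and target of $g$.

### 3.2 Finite Cyclic Groups

**Proposition 3.3.** *Let $C=C_{p^k}$ and $h\ge2$. Then $(D_Cg)_h=g_h$.*

*Proof.* Write $L=L_{K(h)}$ and $\Phi=L\Phi_h$. The norm $L(N_{hC})\to N^{BC}$ is an isomorphism for every $K(h)$-local spectrum $N$ [HS]. So there is a natural map $\int=\epsilon\circ\mathrm{Nm}^{-1}\colon N^{BC}\to N$.

For a pointed space $Z$, there is a natural comparison map $a\colon\Phi\,\mathrm{Map}(BC,Z)\to(\Phi Z)^{BC}$. For $Z=\Omega^\infty X$ it is the usual map $L(X^{BC})\to(LX)^{BC}$, and $\int\circ\,a\circ t_C=\mathrm{id}$. By naturality,
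$$\textstyle\int\circ\,a\circ\Phi(g^{BC})\circ t_C=\Phi(g)\circ\int\circ\,a\circ t_C=\Phi(g).$$
On the other hand, $\Phi(D_Cg)=Lr_C\circ\Phi(g^{BC})\circ t_C$. So it suffices to show that $Lr_C$ and $\int\circ\,a$ agree on $K(h)_*(Y^{BC})$.

They agree on the first summand of (3.1), and $r_C$ vanishes on the second. It remains to see that
$$\textstyle\int\circ\inf\colon(LY)^{B(C/C_p)}\to LY$$
is zero on $K(h)$-homology. By the Künneth formula we may take $Y=\mathbb S$.

Tensoring $K(h)$-locally with Morava $E$-theory gives a map $E^{B(C/C_p)}\to E$ of finite free $E$-modules. For a finite group $G$ and $y\in E^0(BG)$, the character formula for the trace [Ga, §7] reads
$$\int_{BG}y=\frac1{|G|}\sum_{\alpha\colon\mathbb Z_p^h\to G}y(\alpha).$$
Each homomorphism $\mathbb Z_p^h\to C/C_p$ has $p^h$ lifts to $C$. Hence $\int_{BC}\circ\inf=p^{h-1}\int_{B(C/C_p)}$. For $h\ge2$ this vanishes modulo the maximal ideal of $\pi_0E$, as required. ∎

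### 3.3 The Circle

**Proposition 3.4.** *If $g$ is a double loop map, then $D_{C_{p^k}}g$ converges to $\Omega D_{S^1}g$ in $\mathcal M(X,Y)$ as $k\to\infty$.*

*Proof.* We must prove convergence on each finite pointed complex $Z\to\Omega^\infty X$. Applying $\hom(\Sigma^\infty Z,-)$ to $X$ and $Y$, we reduce to proving convergence in $\pi_0Y$ on each $x\in\pi_0X$.

Write $T=S^1$ and $C=C_{p^k}$. For a spectrum $N$ with $T/C$-action, let $\partial$ be the composite
$$\Sigma N\to\Sigma N_{h(T/C)}\xrightarrow{\mathrm{Nm}}N^{h(T/C)}\to N.$$
Being natural in $N$, it is the action of a class in $\pi_1\Sigma^\infty_+(T/C)$. Every such class desuspends to a map $S^3\to S^2\wedge(T/C)_+\simeq S^2\vee S^3$. So on $X^{BC}$ and $Y^{BC}$, the operator $\partial$ is induced by one map of spaces $\Sigma^3BC_+\to\Sigma^2BC_+$. It therefore commutes with the double loop map $g$.

Let $q\colon(-)_{hC}\to(-)_{hT}$ be the projection and $\mathrm{trf}_k\colon\Sigma(-)_{hT}\to(-)_{hC}$ the transfer. On $C$-orbits we have $\partial=\mathrm{trf}_k\circ q$. Transitivity of norms gives $\mathrm{res}\circ\mathrm{Nm}_T=\mathrm{Nm}_C\circ\mathrm{trf}_k$, where $\mathrm{res}$ is restriction from $BT$ to $BC$. Together with the properties of (3.1), these yield
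$$\mathrm{res}\circ t_T=\partial\circ t_C,\qquad s_C\circ\mathrm{res}=\mathrm{trf}_k\circ s_T,\qquad s_C\circ\partial=\mathrm{trf}_k\circ q\circ s_C.$$

Put $z=g(t_Tx)\in\pi_1Y^{BT}$ and $z_k=g(t_Cx)\in\pi_0Y^{BC}$. Since $g$ commutes with $\mathrm{res}$ and $\partial$, the first identity gives $\mathrm{res}\,z=\partial z_k$. Applying $s_C$, we find that
$$s_Tz-q\,s_Cz_k\in\ker(\mathrm{trf}_k)\subseteq\pi_0Y_{hT}.$$

The transfers give an isomorphism $\Sigma Y_{hT}\simeq\lim_kY_{hC_{p^k}}$. Indeed, for $Y=\mathbb S$ the transition maps are bijective on odd homology and zero on even homology. All homotopy groups involved are compact, so there is no $\lim^1$ term. The kernels of the $\mathrm{trf}_k$ thus form a decreasing sequence of closed subgroups with zero intersection. By compactness, $s_Tz-q\,s_Cz_k$ tends to zero. Applying $\epsilon$ shows that $r_Cz_k$ tends to $r_Tz$. ∎

**Theorem 3.5.** *For every $g\in\mathcal M(X,Y)$ there is a map of spectra $f\colon X\to Y$ with $K(h)_*f=g_h$ for all $h\ge2$.*

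*Proof.* Let $S_j\subseteq\mathcal M(\Sigma^jX,\Sigma^jY)$ consist of the maps $g'$ with $g'_h=g_h$ for all $h\ge2$. It is closed by Lemma 3.1, and looping sends $S_{j+1}$ to $S_j$.

Suppose $g'\in S_j$. By Proposition 3.4,
$$\Omega^3D_{S^1}g'=\lim_kD_{C_{p^k}}(\Omega^2g').$$
Proposition 3.3 and Lemma 3.1 then show that $D_{S^1}g'\in S_{j+1}$. Since $g\in S_0$, every $S_j$ is nonempty, and so $\lim_jS_j$ is nonempty by compactness. As $X\simeq\operatorname{colim}_j\Sigma^{-j}\Sigma^\infty\Omega^\infty\Sigma^jX$, each point of this limit comes from a map of spectra. ∎

## 4. Infinite Deloopings and Spectra of Units

After two lemmas in §4.1, we prove Theorem B in §4.2. We treat spectra of units in §4.3, and the case of invertible Frobenius in §4.4. Throughout this section, $L=L_{K(1)}=L_{T(1)}$.

### 4.1 Chromatic Estimates

**Lemma 4.1.** *Let $Y$ be a finite spectrum with finite homotopy groups. Then $\pi_iY\to\pi_iL_{i-1}Y$ is injective for all large $i$.*

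*Proof.* We work $p$-locally; here $Y$ is a finite $p$-local spectrum, say with $c$ cells. Let $Q_h$ be the fiber of $\mathbb S_{(p)}\to L_h\mathbb S_{(p)}$, and $Q_{-1}=\mathbb S_{(p)}$. Each map $Q_h\to Q_{h-1}$ is zero on $BP$-homology [Ra, §§7.5, 8.6]. By induction on cells, a composite of $c$ such maps is zero on $BP_*(-\otimes Y)$.

Since $BP_*BP$ is flat over $BP_*$, a map that is zero on $BP$-homology raises the Adams–Novikov filtration of homotopy classes. So the image of $\pi_i(Q_{i-1}\otimes Y)\to\pi_iY$, which is the kernel in question, has filtration at least $\lfloor i/c\rfloor$.

By the Hopkins–Smith form of the nilpotence theorem (see [Ma]), the filtration of nonzero classes in $\pi_i$ of a bounded below spectrum is bounded by a function that is $o(i)$. The kernel therefore vanishes for large $i$. ∎

**Lemma 4.2.** *Let $F$ be a spectrum with finite homotopy groups which is $T(h)$-acyclic for all $h\ge1$. For $i\ge2$, the space $\Omega^\infty\tau_{\ge i}F$ is $K(h)$-acyclic for $0\le h<i$.*

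*Proof.* Fix $h<i$. By a theorem of Bousfield ([B2]; see also [LMMT, §2]), there is an integer $d$ with the following property: a $d$-connected $p$-local space whose $v_j$-periodic homotopy groups vanish for $0\le j\le h$ is $K(h)$-acyclic. This applies to $\Omega^\infty\tau_{>d}F$, and we may assume $d\ge i$.

The space $\Omega^\infty\tau_{\ge i}F$ is built from it by finitely many fibrations involving spaces $K(\pi,j)$, with $\pi$ a finite $p$-group and $j>h$. These are $K(h)$-acyclic by [RW]. A fibration with acyclic fiber and base has acyclic total space. ∎

### 4.2 Deloopings of $\Omega^\infty Y$

**Theorem 4.3.** *Let $Y$ be finite, and let $g\colon\tau_{\ge a}\Omega^\infty X\simeq\tau_{\ge a}\Omega^\infty Y$ be an equivalence of pointed spaces. Put $\log=\lambda_Y^{-1}\Phi_\infty(g)\lambda_X$. Then $\log$ is a $T(h)$-equivalence for all $h\ge2$, and the square formed by $\log$ and $L\log$ is cartesian in large degrees.*

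*Proof.* Neither claim changes if we replace $X$ by $\tau_{\ge a}X$, with $a\ge1$. We do so, and regard $g$ as an element of $\mathcal M(X,Y)$.

*Heights at least two.* Let $h\ge2$. The map $\Phi_h(g)$ is an isomorphism, so Theorem 3.5 provides a $K(h)$-equivalence $f\colon X\to Y$. Naturality of $\lambda$ gives $f=e\circ\log$, where
$$e=\lambda_Y^{-1}\circ\Phi_\infty(\Omega^\infty f)\circ\Phi_\infty(g)^{-1}\circ\lambda_Y.$$
Thus $K(h)_*\log$ is injective. Its source and target have the same finite rank over $K(h)_*$, so it is bijective.

Since $L_{T(h)}X\simeq L_{T(h)}Y$, the cofiber $Q$ of $L_{T(h)}\log$ is dualizable in $T(h)$-local spectra. Its endomorphism ring $Q\otimes Q^\vee$ is $K(h)$-acyclic. By the nilpotence theorem, a $K(h)$-acyclic ring spectrum is $T(h)$-acyclic [LMMT, §2]. Hence $Q=0$.

*Coefficients of type two.* Let $U$ be the cofiber of a $v_1$-self map of a mod $p$ Moore space $M$. Put
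$$X'=\hom(\Sigma^\infty U,X),\qquad Y'=\hom(\Sigma^\infty U,Y).$$
Let $F'$ be the fiber of $\log\colon X'\to Y'$. These three spectra have finite homotopy groups. The spectrum $F'$ is $T(h)$-acyclic for $h\ge2$ by the first step, and for $h=1$ because $U$ has type two.

The map $g$ induces $g'\colon\Omega^\infty X'\to\Omega^\infty Y'$, which is bijective on $\pi_i$ for $i\ge a$. By Lemma 4.2, the composite
$$\Omega^\infty\tau_{\ge i}F'\to\Omega^\infty X'\xrightarrow{g'}\Omega^\infty Y'\to\Omega^\infty L_{i-1}Y'$$
is null, since its adjoint maps an $L_{i-1}$-acyclic spectrum to a local one. For large $i$, the last two maps are injective on $\pi_i$, by Lemma 4.1. So $\pi_iF'\to\pi_iX'$ is zero, and $\log\colon\pi_iX'\to\pi_iY'$ is injective. These finite groups have the same order, so this map is bijective. Hence $F'$ is bounded above.

*Conclusion.* Let $F$ be the total fiber of the square. It is $T(1)$-acyclic. Moreover $\hom(\Sigma^\infty U,F)\simeq F'$, because $\hom(\Sigma^\infty U,-)$ kills $K(1)$-local spectra. So $v_1$ acts bijectively on $\pi_*\hom(\Sigma^\infty M,F)$ in large degrees, while inverting $v_1$ gives zero. These groups therefore vanish in large degrees. As $F$ is $p$-complete, it is bounded above. ∎

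The logarithm has a universal property. In particular, up to an automorphism of $Y$, it does not depend on the ultrafilter.

**Corollary 4.4.** *In the situation of Theorem 4.3, $\log^*\colon\hom(Y,Y')\to\hom(X,Y')$ is an isomorphism for every finite $Y'$.*

*Proof.* The fiber of $\log$ is an extension of a $K(1)$-local spectrum by a bounded above one. The former has no homology, so it admits no nonzero maps to $Y'$. The latter is a colimit of finite extensions of Eilenberg–MacLane spectra, which admit none by Lin's theorem $\hom(\mathbb F_p,\mathbb S)=0$ [Li]. ∎

### 4.3 The Spectrum of Units

Let $R$ be a finite commutative ring spectrum, and put $X=\mathrm{gl}_1R$. The map $x\mapsto x-1$ and Theorem 4.3 give
$$\log\colon X\to R,$$
naturally in $R$. By (S1), $\mathrm{can}_R\colon R\to R^{tC_p}$ is invertible. We define ring maps $\pi\colon R^{BC_p}\to R$ and $\varphi\colon R\to R$ by composing $\mathrm{can}_R^{-1}$ with the projection $R^{BC_p}\to R^{tC_p}$ and with the Tate-valued Frobenius, respectively.

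For a $K(1)$-local spectrum, let $\int$ be as in Proposition 3.3. By definition, $\int\circ\inf$ is multiplication by $|BC_p|$.

**Proposition 4.5.** *There is an isomorphism $\sigma\colon LX\simeq L(X^{tC_p})$, natural in $R$, such that*
$$L(\mathrm{can}_X)=\sigma\circ(1-|BC_p|\varphi).$$

*Proof.* We only use $K(1)$-localizations, so we may ignore $p$-completions and connective covers. In particular, we identify $X^{BC_p}$ with $\mathrm{gl}_1(R^{BC_p})$, and obtain $\pi\colon X^{BC_p}\to X$.

By (3.1) and $K(1)$-local Tate vanishing,
$$(a,\pi)\colon L(R^{BC_p})\to(LR)^{BC_p}\oplus LR$$
is an isomorphism. Both components are induced by ring maps, and $\Phi_1$ gives an isomorphism $L\,\mathrm{gl}_1(-)\simeq L(-)$ natural in ring maps. Hence
$$(a,\pi)\colon L(X^{BC_p})\to(LX)^{BC_p}\oplus LX\tag{4.1}$$
is an isomorphism as well.

We claim that $\pi\circ\mathrm{Nm}=\varphi\circ\epsilon$ as maps $X_{hC_p}\to X$. The group $BC_p$ acts on itself by translation, and the norm is equivariant for this action. So is $\mathrm{can}_R$, for the trivial action on $R$, which makes $\pi$ invariant. Since $X_{hC_p}$ is the free object on $X$, it suffices to show that $\pi\circ t_{C_p}=\varphi$.

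The transfer of $X$ is the total power operation
$$\Omega^\infty R\to\Omega^\infty(R^{\otimes p})^{hC_p}\to\Omega^\infty R^{BC_p}.$$
The first arrow, followed by the projection to the Tate construction, is a lax symmetric monoidal transformation out of $\Omega^\infty$. Such transformations are unique [Ni], so it agrees with the Tate diagonal, as a map of multiplicative monoids. The claim now follows from the definition of the Frobenius.

Let $\iota\colon LX\to L(X^{BC_p})$ be the inclusion of the second summand of (4.1), and let $\sigma$ be its composite with the projection to $L(X^{tC_p})$. Since $a\circ\mathrm{Nm}$ is invertible, so is $\sigma$. We have
$$\inf=\mathrm{Nm}\circ(a\circ\mathrm{Nm})^{-1}\circ a\circ\inf\ +\ \iota\circ(1-|BC_p|\varphi).$$
Indeed, both sides have the same composite with $a$. By the claim, the two terms on the right have composites $|BC_p|\varphi$ and $1-|BC_p|\varphi$ with $\pi$, and their sum is $\pi\circ\inf=1$. Projecting to $L(X^{tC_p})$ kills the first term and gives the formula. ∎

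**Theorem 4.6.** *There is an isomorphism $v\colon LX\simeq LR$ with $L\log=(1-|BC_p|\varphi)\circ v$. Consequently, the square of Theorem C, with left map $X\to LX\xrightarrow{v}LR$, is cartesian in large degrees.*

*Proof.* Let $F_0$ be the fiber of $\log$. By Theorem 4.3, the fiber $F$ of $F_0\to LF_0$ is bounded above. Both $F_{hC_p}$ and $F^{hC_p}$ are then $K(1)$-acyclic: the first is a colimit of acyclic spectra, and the second is bounded above. The spectrum $(LF_0)^{tC_p}$ is $K(1)$-acyclic by [HS]. So $F_0^{tC_p}$ is $K(1)$-acyclic, and $L(\log^{tC_p})$ is an isomorphism.

Set
$$v=L(\mathrm{can}_R^{-1}\circ\log^{tC_p})\circ\sigma.$$
Naturality of the canonical map gives $\log=\mathrm{can}_R^{-1}\circ\log^{tC_p}\circ\,\mathrm{can}_X$. By Proposition 4.5, $L\log=v\circ(1-|BC_p|\varphi)$. The isomorphism $v$ is natural in $R$, so it commutes with the ring map $\varphi$. This proves the formula, and the last assertion is Theorem 4.3. ∎

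### 4.4 Perfect Ring Spectra

Following [Ca], call $R$ *perfect* if its Tate-valued Frobenius is invertible. Examples are the spherical Witt vectors of finite fields. For such $R$, multiplication by $p$ is invertible on the strict Picard spectrum $\tau_{\ge0}\hom(\mathbb Z,\mathrm{pic}(R))$ [Ca, §4.2]. This removes the restriction to large degrees.

**Theorem 4.7.** *Let $R$ be finite and perfect, and let $P$ be the pullback of*
$$R\to LR\xleftarrow{\,1-|BC_p|\varphi\,}LR.$$
*Then $\mathrm{gl}_1R\to P$ is bijective on $\pi_i$ for $i\ge1$ and injective on $\pi_0$.*

*Proof.* By the quoted result, $\pi_i\hom(\mathbb F_p,\mathrm{pic}(R))=0$ for $i\ge0$. Passing to the connected cover and desuspending, we get
$$\pi_i\hom(\mathbb F_p,\mathrm{gl}_1R)=0\qquad\text{for } i\ge-1.$$
We have $\hom(\mathbb F_p,R)=0$ by Lin's theorem, and $\hom(\mathbb F_p,LR)=0$ because $\mathbb F_p$ is $K(1)$-acyclic. So the fiber $F$ of $\mathrm{gl}_1R\to P$ satisfies $\hom(\mathbb F_p,F)\simeq\hom(\mathbb F_p,\mathrm{gl}_1R)$.

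By Theorem 4.6, $F$ is bounded above. Suppose its top nonzero homotopy group lies in a degree $i\ge0$. Then $\pi_iF/p=\mathrm{Ext}(\mathbb F_p,\pi_iF)$ injects into $\pi_{i-1}\hom(\mathbb F_p,F)=0$. Since $\pi_iF$ is derived $p$-complete, it vanishes, a contradiction. Hence $\pi_iF=0$ for all $i\ge0$. ∎
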